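\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\cS}{[\![\Sigma]\!]}
\newcommand{\eps}{\varepsilon}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\cof}{cof}

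\title{On $SU(2)$ Yang--Mills--Higgs Fields That Concentrate\\
on Minimal Submanifolds of Codimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $SU(2)$ Yang--Mills--Higgs equations on a closed oriented Riemannian manifold of dimension $n\ge4$ in the limit of large mass and small Higgs coupling. We prove that every nondegenerate, null-homologous minimal submanifold of codimension three, stable or not, is the concentration set of the energy and the magnetic charge of a family of solutions. The solutions are smooth if $n=4$. If $n\ge5$, they are stationary weak solutions that are smooth outside a closed set of vanishing $(n-4)$-dimensional measure.

The solutions come from a trust-region subproblem whose objective is the maximum of the energy over a finite-dimensional family of local variations. The argument needs no Palais--Smale condition, no gradient flow, and no gluing.
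\end{abstract}

\section{Introduction}

Let $n\ge4$ and $m\coloneqq n-3$. Let $(M,g)$ be a closed oriented Riemannian manifold of dimension $n$. We look for an $SU(2)$-connection $A$ and an $\mathfrak{su}(2)$-valued Higgs field $\Phi$ that solve
\begin{equation}\label{eq:p}
\eps^2d_A^*F_A=[d_A\Phi,\Phi],\qquad
\eps^2d_A^*d_A\Phi=2\lambda_\eps(1-|\Phi|^2)\Phi.\tag{P}
\end{equation}
These are the Euler--Lagrange equations of the Yang--Mills--Higgs energy
\[
E_\eps(A,\Phi)\coloneqq\int_Me_\eps(A,\Phi),\qquad
e_\eps(A,\Phi)\coloneqq\frac1{4\pi}\Big(\eps|F_A|^2+\frac1\eps|d_A\Phi|^2+\frac{\lambda_\eps}{\eps^3}(1-|\Phi|^2)^2\Big).
\]
The mass $1/\eps$ is large. Throughout, the Higgs coupling $\lambda_\eps>0$ satisfies
\begin{equation}\label{eq:coupling}
\lambda_\eps\to0\quad\text{and}\quad\lambda_\eps/\eps^2\to\infty\qquad\text{as }\eps\to0,
\end{equation}
for example $\lambda_\eps=\eps$. The potential cannot be omitted, because $\lambda_\eps=0$ forces $d_A\Phi=0$ on a closed manifold.

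Several energies of this kind approximate the area, and it is a basic question whether a \emph{given} minimal submanifold is a limit of their critical points. For isolated local minimizers of the area, the answer follows from $\Gamma$-convergence by the argument of Kohn and Sternberg \cite{KS}. Unstable submanifolds are harder. Gluing methods have been used for the Allen--Cahn energy in codimension one \cite{PR,CG} and for the abelian Higgs energy in codimension two \cite{BdP}. Jerrard and Sternberg \cite{JSt} started a variational approach, which was carried out for geodesics in three-manifolds in \cite{CJS}. De Philippis and Pigati \cite{DPP} completed it for nondegenerate minimal submanifolds of codimensions one and two. Their work is the closest to ours. It relies on a global gradient flow of the energy and on the convergence of this flow to a Brakke flow with a lower density bound.

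In codimension three the natural candidate is $E_\eps$, whose particles in $\R^3$ are magnetic monopoles \cite{JT}. Donaldson and Segal \cite{DS} predicted that monopoles of large mass on manifolds of special holonomy concentrate on calibrated submanifolds of codimension three. Concentration at points of three-manifolds has been studied in \cite{FO,CFL}. Parise, Pigati, and Stern \cite{PPS} proved that the energy $\Gamma$-converges to the $(n-3)$-dimensional area. They work without a potential and impose $\int(1-|\Phi|)^2=o(\eps)$, which here follows from \eqref{eq:coupling} and an energy bound.

To the best of our knowledge, the question above has remained open for $E_\eps$. The method of \cite{DPP} does not apply. The Yang--Mills term is critical for $n=4$ and supercritical for $n\ge5$, so neither the Palais--Smale condition nor a smooth global gradient flow is available. No monotonicity formula with the scaling of codimension three is known either.

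\paragraph{Contribution}
Let $\Sigma\subset M$ be a closed embedded oriented minimal submanifold of dimension $m$ that is null-homologous and nondegenerate up to isometries of $M$. In Theorem \ref{thm:main} we construct stationary weak solutions $(A_\eps,\Phi_\eps)$ of \eqref{eq:p} for all small $\eps$ such that
\[
e_\eps(A_\eps,\Phi_\eps)\vol\weakto\Ha^m\mres\Sigma
\qquad\text{and}\qquad
-\tfrac1{2\pi}\langle F_{A_\eps}\wedge d_{A_\eps}\Phi_\eps\rangle\weakto\cS .
\]
They are smooth outside a closed $\Ha^{n-4}$-null set, and hence everywhere if $n=4$. There is no condition on the Morse index or the normal bundle of $\Sigma$. We do not show that the singular set is empty for $n\ge5$.

The method comes from the work of Manns and Schiemann \cite{MS} on integer optimal control. They solve trust-region subproblems in which the interfacial energy is kept exactly and the trust region is a ball of a weak norm. They show that the solutions converge \emph{strictly}, that is without loss of energy. Taylor expansions along \emph{local variations} then turn a violation of stationarity into a competitor with sufficient decrease. That scheme only descends. To reach saddle points, we move finitely many local variations into the objective of the subproblem and maximize over them. The new objective is still lower semicontinuous, and strict convergence makes the inner maximization uniformly concave. Eliminating finitely many concave directions is classical for smooth functionals \cite{Am}. Concavity along families of diffeomorphisms is used in \cite{MN}, and limits of second inner variations are studied in \cite{LS}.

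The subproblem needs a weakly closed class of connections with a regularity theory. For a more restrictive class than ours, weak closure is due to Petrache and Rivi\`ere \cite{PeR}, and partial regularity in dimension five is due to Caniato and Rivi\`ere \cite{CR}. We give direct proofs in every dimension, building on \cite{MR,TT}.

\paragraph{Structure of the remainder}
Section \ref{sec:primer} introduces weak pairs and strict convergence. Section \ref{sec:lv} expands the energy along local variations. Section \ref{sec:opt} treats the local optimality of $\Sigma$ and defines stationarity. The subproblem is stated in Section \ref{sec:tr}, and its asymptotics give the main theorem in Section \ref{sec:asym}. Section \ref{sec:concl} concludes. The appendices contain the proofs of weak closure, $\Gamma$-convergence, and partial regularity.

\section{Notation and Primer on Weak Pairs}\label{sec:primer}

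We identify $SU(2)$ with the unit quaternions $S^3\subset\HH$ and its Lie algebra with $\operatorname{Im}\HH=\R^3$, so that $[a,b]=2a\times b$. We write $F_A=dA+A\wedge A$, $d_A\Phi=d\Phi+[A,\Phi]$, and $|F|^2=\sum_{i<j}|F_{ij}|^2$ in an orthonormal frame. Derivatives are distributional. The space of \emph{weak pairs} is
\[
\X\coloneqq\{w=(A,\Phi)\mid A\in L^2,\ F_A\in L^2,\ \Phi\in L^4,\ d_A\Phi\in L^2\}.
\]
A \emph{gauge} is a map $h\in W^{1,2}(M;S^3)$. It acts by $A^h=h^{-1}dh+h^{-1}Ah$ and $\Phi^h=h^{-1}\Phi h$. Because $dA=F_A-A\wedge A\in L^1$, the product rule holds for products of $A$ with functions in $W^{1,2}\cap L^\infty$, by bounded approximation of these functions. Thus $F_A$ and $d_A\Phi$ transform by conjugation, and $\X$ and $E_\eps$ are gauge invariant.

For a current $T$ we denote the mass by $\Mass(T)$ and the mass measure by $\|T\|$. A $3$-form $\alpha$ with distributional coefficients is identified with the $m$-current $\omega\mapsto\int\alpha\wedge\omega$.

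Let $b$ be smooth and concave with $b(r)=r$ for $r\le1$ and $b$ constant for $r\ge2$. Put $\beta(z)\coloneqq b(|z|)z/|z|$ and $\Psi\coloneqq\beta(\Phi)$. Then $d_A\Psi=D\beta(\Phi)d_A\Phi$, and $D\beta$ is symmetric with eigenvalues in $[0,1]$. In particular $\Psi\in W^{1,2}\cap L^\infty$. The \emph{charge} of $w\in\X$ is the gauge invariant $m$-cycle
\begin{equation}\label{eq:charge}
T(w)\coloneqq-\frac1{2\pi}d\langle F_A,\Psi\rangle,
\quad\text{that is}\quad
T(w)(\omega)=\frac1{2\pi}\int_M\langle F_A,\Psi\rangle\wedge d\omega .
\end{equation}
We write $E_\eps(w;\hat g)$ for the energy with respect to another smooth metric $\hat g$. The next lemma is proven in Appendix \ref{app:aux}.

\begin{lemma}\label{lem:weak}
\begin{enumerate}[label=\emph{(\alph*)}]
\item For $w\in\X$ we have $T(w)=-\frac1{2\pi}\langle F_A\wedge d_A\Psi\rangle$. Moreover, $|T(w)(\omega)|\le\int|\omega|\,e_\eps(w)$ for every pointwise simple $m$-form $\omega$, and $\Mass(T(w))\le CE_\eps(w)$.
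\item Let $\eps$ be fixed and let $(w_j)_j\subset\X$ have bounded energy. Then there are a subsequence and $w\in\X$ such that $T(w_j)\weakto T(w)$ and $E_\eps(w;\hat g)\le\liminf_jE_\eps(w_j;\hat g)$ for every smooth metric $\hat g$.
\end{enumerate}
\end{lemma}

The following assumption is in force from now on.

\begin{assumption}\label{ass:sigma}
Let $\Sigma\subset M$ be a smooth closed embedded oriented minimal submanifold of dimension $m$, not necessarily connected. Let its class in $H_m(M;\Z)$ vanish. Let every Jacobi field of $\Sigma$ be the normal part of a Killing field of $M$.
\end{assumption}

The last condition holds if $\Sigma$ is nondegenerate, that is if it has no nonzero Jacobi field. For a generic metric this is true of all closed embedded minimal submanifolds \cite{W91}. Because charges are exact, the vanishing of the real homology class of $\Sigma$ is necessary for $T(w_\eps)\weakto\cS$. Here $\cS$ is the current of $\Sigma$, and we put $|\Sigma|\coloneqq\Ha^m(\Sigma)$.

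Let $\omega_0$ be a smooth $m$-form with $|\omega_0|\le1$ that restricts to the volume form of $\Sigma$. We fix smooth $m$-forms $\vartheta_1,\vartheta_2,\dots$ with $\|\vartheta_j\|_{C^1}\le1$ whose span is dense in $C^0$, where $\vartheta_1$ is a positive multiple of $\omega_0$. The norm
\[
\|T\|_*\coloneqq\sum_j2^{-j}|T(\vartheta_j)|
\]
metrizes weak convergence on sets of bounded mass. It plays the role of the $L^1$-norm in \cite{MS}.

\begin{definition}
A family $(w_\eps)_\eps\subset\X$ \emph{converges strictly} to $\Sigma$ if $T(w_\eps)\weakto\cS$ and $E_\eps(w_\eps)\to|\Sigma|$ as $\eps\to0$.
\end{definition}

We need the following version of the $\Gamma$-convergence theorem of \cite{PPS}. Because our pairs are not smooth, we prove it in Appendix \ref{app:gamma}.

\begin{proposition}\label{prp:gamma}
\begin{enumerate}[label=\emph{(\alph*)}]
\item Let $\eps_j\to0$ and $w_j\in\X$ with $\sup_jE_{\eps_j}(w_j)<\infty$. Then, along a subsequence, $T(w_j)\weakto T$ and $e_{\eps_j}(w_j)\vol\weakto\mu$, where $T$ is an integral cycle and $\|T\|\le\mu$.
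\item There is a family in $\X$ that converges strictly to $\Sigma$.
\end{enumerate}
\end{proposition}

By (a), strict convergence implies $e_\eps(w_\eps)\vol\weakto\Ha^m\mres\Sigma$.

\section{Local Variations}\label{sec:lv}

As $M$ is closed, no condition on supports is needed in the next definition.

\begin{definition}
A \emph{local variation} is a smooth family $(k_s)_s$ of diffeomorphisms of $M$, defined for $s$ near $0$ in a Euclidean space, with $k_0=\mathrm{id}$. An orientation-preserving diffeomorphism $k$ acts on $\X$ by $k^\#(A,\Phi)\coloneqq((k^{-1})^*A,\Phi\circ k^{-1})$.
\end{definition}

A change of variables gives
\begin{equation}\label{eq:push}
E_\eps(k^\#w)=E_\eps(w;k^*g)\qquad\text{and}\qquad T(k^\#w)(\omega)=T(w)(k^*\omega).
\end{equation}

Let $Q$ be the second variation of the area of $\Sigma$. We choose $L^2$-orthonormal eigensections $\phi_1,\dots,\phi_N$ of the Jacobi operator such that $\phi_1,\dots,\phi_\ell$ belong to the negative eigenvalues $\mu_1\le\dots\le\mu_\ell$ and $\phi_{\ell+1},\dots,\phi_N$ span the kernel. Thus $\ell$ is the Morse index. We extend the $\phi_a$ by parallel transport along normal geodesics and cut them off away from $\Sigma$. Then
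\begin{equation}\label{eq:parallel}
\nabla_\nu\phi_a=0\quad\text{on $\Sigma$ for every normal vector $\nu$.}
\end{equation}
For $t\in\R^\ell$ let $f_t$ be the time-one flow of $\sum_{a\le\ell}t_a\phi_a$, and let
\[
G_{\eps,w}(t)\coloneqq E_\eps(f_t^\#w).
\]
By \eqref{eq:push}, $t$ enters only through the smooth metric $f_t^*g$. Hence $G_{\eps,w}$ is smooth for every $w\in\X$, and
\begin{equation}\label{eq:der}
|\nabla^jG_{\eps,w}(t)|\le C_jE_\eps(w)\qquad\text{for }|t|\le1,
\end{equation}
where $C_j$ is independent of $\eps$ and $w$.

A general local variation distorts the cross section of a monopole, which costs energy at second order. Condition \eqref{eq:parallel} reduces this cost to fourth order.

\begin{lemma}\label{lem:taylor}
Let $w_\eps$ converge strictly to $\Sigma$. Then
\[
\limsup_{\eps\to0}\big|G_{\eps,w_\eps}(t)-\Ha^m(f_t(\Sigma))\big|\le C|t|^4\qquad\text{for }|t|\le1.
\]
\end{lemma}

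\begin{proof}
The energy outside any neighborhood of $\Sigma$ tends to zero. By a partition of unity we may therefore work near a point of $\Sigma$. We choose an oriented orthonormal frame $e_1,\dots,e_n$ such that $e_4,\dots,e_n$ is an oriented tangent frame along $\Sigma$. We abbreviate $(B_1,B_2,B_3)\coloneqq(F_{23},F_{31},F_{12})$ and write $D_i$ for the covariant derivative in direction $e_i$. Bogomolny's completion of the square reads
\begin{equation}\label{eq:bog}
4\pi\big(e_\eps(w_\eps)-q_\eps\big)=\sum_{i\le3}\big|\eps^{1/2}B_i+\eps^{-1/2}D_i\Psi\big|^2+R_\eps,
\qquad q_\eps\coloneqq-\frac1{2\pi}\sum_{i\le3}\langle B_i,D_i\Psi\rangle .
\end{equation}
Here $R_\eps$ is the sum of the potential term, the terms $\eps|F_{ij}|^2$ with $i<j$ and $j>3$, and
\[
\frac1\eps\Big(|d_A\Phi|^2-\sum_{i\le3}|D_i\Psi|^2\Big)
\ge\frac1\eps\sum_{i\le3}|D_i\Phi-D_i\Psi|^2+\frac1\eps\sum_{i>3}|D_i\Phi|^2 .
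\]
The inequality holds because the eigenvalues of $D\beta$ lie in $[0,1]$.

Lemma \ref{lem:weak}(a) gives $\int\zeta q_\eps=T(w_\eps)(\zeta\,e^4\wedge\dots\wedge e^n)\to\int_\Sigma\zeta$ for test functions $\zeta$. The same limit holds for $\int\zeta e_\eps(w_\eps)$. Hence the right hand side of \eqref{eq:bog} tends to zero in $L^1_{\mathrm{loc}}$. Along a subsequence, the $3\times3$ matrices $\frac{\eps}{4\pi}\langle B_i,B_j\rangle$ and $\frac1{4\pi\eps}\langle D_i\Phi,D_j\Phi\rangle$ therefore converge to the same positive semidefinite measure $\sigma$, and $\operatorname{tr}\sigma=\frac12\Ha^m\mres\Sigma$. The other components and the potential do not contribute in the limit.

Let $\gamma$ be the Gram matrix of $e^1,e^2,e^3$ with respect to $f_t^*g$, and let $\mathcal J$ be the Jacobian determinant of $f_t$. Then the energy measures of $w_\eps$ with respect to $f_t^*g$ converge to
\[
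\mathcal J\,(\cof\gamma+\gamma):\sigma=\mathcal J\sqrt{\det\gamma}\;(\tilde\gamma^{-1}+\tilde\gamma):\sigma,
\qquad\tilde\gamma\coloneqq\gamma/\sqrt{\det\gamma}.
\]
By Jacobi's identity for complementary minors, $\mathcal J\sqrt{\det\gamma}$ is the tangential Jacobian of $f_t$ on $\Sigma$. By \eqref{eq:parallel}, $\gamma=I+O(|t|^2)$ on $\Sigma$. Thus $\tilde\gamma^{-1}+\tilde\gamma=2I+O(|t|^4)$, and the area formula gives the claim.
\end{proof}

\begin{corollary}\label{cor:concave}
There are $\kappa>0$ and $\tau\in(0,1]$ such that every family $w_\eps$ that converges strictly to $\Sigma$ has the following properties.
\begin{enumerate}[label=\emph{(\alph*)}]
\item For small $\eps$ we have $\nabla^2G_{\eps,w_\eps}\le-2\kappa I$ on $\{|t|\le\tau\}$.
\item The maximizer $t_\eps$ of $G_{\eps,w_\eps}$ on this ball satisfies $t_\eps\to0$ and $G_{\eps,w_\eps}(t_\eps)\to|\Sigma|$.
\end{enumerate}
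\end{corollary}

\begin{proof}
There is nothing to prove for $\ell=0$. We abbreviate $G_\eps\coloneqq G_{\eps,w_\eps}$. By \eqref{eq:der}, every sequence of these functions with $\eps\to0$ has a subsequence that converges in $C^2$. By Lemma \ref{lem:taylor}, the limit agrees with $t\mapsto\Ha^m(f_t(\Sigma))$ up to $O(|t|^4)$. Because $\Sigma$ is minimal, we obtain
\[
\nabla G_\eps(0)\to0\qquad\text{and}\qquad\nabla^2G_\eps(0)\to\operatorname{diag}(\mu_1,\dots,\mu_\ell).
\]
We choose $\kappa\coloneqq|\mu_\ell|/4$. Then (a) follows from \eqref{eq:der} with $j=3$, for a radius $\tau$ that depends only on $\kappa$, $C_3$, and $|\Sigma|$. Finally, $0\le G_\eps(t_\eps)-G_\eps(0)\le|\nabla G_\eps(0)||t_\eps|-\kappa|t_\eps|^2$ gives (b).
\end{proof}

\section{Locally Optimal Cycles and First-order Optimality Conditions}\label{sec:opt}

We first penalize the directions $\phi_1,\dots,\phi_N$, using the forms of \cite{DPP}. Points near $\Sigma$ are written as $\exp_x(y)$ with $x\in\Sigma$ and $y$ normal, and $\mathrm{pr}$ denotes the projection to $x$. Let $\omega_a$ be a smooth $m$-form that equals $\langle y,\phi_a(x)\rangle\,\mathrm{pr}^*\!\vol_\Sigma$ near $\Sigma$, and let
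\[
P(T)\coloneqq(T(\omega_1),\dots,T(\omega_N)).
\]
On the graph of a small normal section $y$, the components of $P$ are $(y,\phi_a)_{L^2}$. By Cartan's formula, the Lie derivative along a vector field $X$ satisfies
\begin{equation}\label{eq:lie}
\cS(\mathcal L_X\omega_a)=(X,\phi_a)_{L^2(\Sigma)}.
\end{equation}
We fix $\Lambda>0$ so large that, for some $c>0$ and all normal sections $y$,
\begin{equation}\label{eq:coercive}
\tfrac12Q(y)+\Lambda\sum_{a\le N}(y,\phi_a)_{L^2}^2\ge c\|y\|_{W^{1,2}}^2 .
\end{equation}

The next lemma is a form of a theorem of White \cite{W94}. For nondegenerate $\Sigma$ it is contained in \cite{DPP}. We include a proof that allows for Jacobi fields. It follows the selection principle of \cite{CL}.

\begin{lemma}\label{lem:white}
There is $\Delta>0$ such that $\cS$ is the only integral $m$-cycle $T$ with $\|T-\cS\|_*\le\Delta$ and $\Mass(T)+\Lambda|P(T)|^2\le|\Sigma|$.
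\end{lemma}

\begin{proof}
We abbreviate $\delta(T)\coloneqq\|T-\cS\|_*$. If the claim fails, there are integral cycles $T_j$ with $\Mass(T_j)+\Lambda|P(T_j)|^2\le|\Sigma|$ and $0<\delta_j\coloneqq\delta(T_j)\to0$. The choice of $\vartheta_1$ gives a constant $C_0$ such that
\[
\Mass(T)\ge T(\omega_0)\ge|\Sigma|-C_0\delta(T)\qquad\text{for all }T.
\]
By the Federer--Fleming compactness theorem, the functional
\[
T\mapsto\Mass(T)+\Lambda|P(T)|^2+(C_0+1)|\delta(T)-\delta_j|
\]
has a minimizer $S_j$ among all integral $m$-cycles. Comparison with $T_j$ shows that the minimum is at most $|\Sigma|$. Hence $S_j\ne\cS$, $\Mass(S_j)\le|\Sigma|$, and $\delta(S_j)\le(C_0+1)\delta_j$. It follows that $S_j\weakto\cS$ and $\|S_j\|\weakto\Ha^m\mres\Sigma$.

Let $k_s$ be the flow of a vector field $X$. Since $\partial S_j=0$, the homotopy formula gives
\[
|S_j(k_s^*\omega)-S_j(\omega)|\le\|d\omega\|_{C^0}\Big(|s|\int|X|\,d\|S_j\|+o(s)\Big),
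\]
where $o(s)$ does not depend on $\omega$. This bounds the change of the two penalty terms. By minimality, the first variation of the mass of $S_j$ is at most $C\int|X|\,d\|S_j\|$ in absolute value, with $C$ independent of $j$. Thus the associated integral varifolds have uniformly bounded mean curvature.

The monotonicity formula shows that their supports converge to $\Sigma$. By Allard's theorem \cite{Al} and the constancy theorem, $S_j$ is for large $j$ the graph of a normal section $y_j$, with multiplicity one, and $y_j\to0$ in $C^1$. Taylor expansion of the area and \eqref{eq:coercive} yield
\[
|\Sigma|\ge\Mass(S_j)+\Lambda|P(S_j)|^2\ge|\Sigma|+(c-o(1))\|y_j\|_{W^{1,2}}^2 .
\]
Hence $y_j=0$ for large $j$, which contradicts $S_j\ne\cS$.
\end{proof}

Next we define our notion of solution.

\begin{definition}\label{dfn:stat}
A \emph{variation} of $v=(A,\Phi)\in\X$ is a curve of one of the following two kinds: $v_s=(A+sa,\Phi+s\psi)$ with smooth $a$ and $\psi$, or $v_s=k_s^\#v$ with a one-parameter local variation $(k_s)_s$. We call $v$ \emph{stationary} if $\frac{d}{ds}E_\eps(v_s)|_{s=0}=0$ for every variation.
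\end{definition}

Variations of the first kind give the weak form of \eqref{eq:p}. Those of the second kind say that the stress-energy tensor is divergence free. This leads to the following result, which is proven in Appendix \ref{app:reg}.

\begin{theorem}\label{thm:reg}
Let $v=(A,\Phi)\in\X$ be stationary. Then $|\Phi|\le1$. Moreover, there is a closed set $S\subset M$ with $\Ha^{n-4}(S)=0$ such that, near every point of $M\setminus S$, the pair $v$ is gauge equivalent to a smooth solution of \eqref{eq:p}.
\end{theorem}

A gauge that relates two smooth connections is smooth. Thus the local solutions define a smooth solution on a smooth $SU(2)$-bundle over $M\setminus S$.

\section{Trust-region Subproblem}\label{sec:tr}

Let $\kappa$ and $\tau$ be as in Corollary \ref{cor:concave}, and let $\Delta$ be as in Lemma \ref{lem:white}. None of them depends on $\eps$. Our subproblem is
\begin{equation}\label{eq:tr}
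\begin{aligned}
\min_{w\in\X}\ \ &J_\eps(w)\coloneqq\max_{|t|\le\tau}E_\eps(f_t^\#w)+\Lambda|P(T(w))|^2\\
\text{s.t.}\ \ &\|T(w)-\cS\|_*\le\Delta .
\end{aligned}\tag{TR}
\end{equation}

\begin{proposition}\label{prp:exist}
For all small $\eps$, problem \eqref{eq:tr} has a minimizer.
\end{proposition}

\begin{proof}
The feasible set is nonempty for small $\eps$ by Proposition \ref{prp:gamma}(b). Because $E_\eps\le J_\eps$, Lemma \ref{lem:weak}(b) applies to a minimizing sequence $(w_j)_j$ and gives a pair $w$. The charges converge weakly with bounded mass. Hence $w$ is feasible and the penalty terms converge. For every $t$, Lemma \ref{lem:weak}(b) with $\hat g=f_t^*g$ gives $E_\eps(f_t^\#w)\le\liminf_jE_\eps(f_t^\#w_j)$. Thus $J_\eps(w)\le\liminf_jJ_\eps(w_j)$.
\end{proof}

The next lemma is the counterpart of the Cauchy point argument in \cite{MS}. Concavity ensures that a decrease of first order survives the inner maximization.

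\begin{lemma}\label{lem:cauchy}
Let $w$ minimize \eqref{eq:tr} with $\|T(w)-\cS\|_*<\Delta$. Assume that $\nabla^2G_{\eps,w}\le-2\kappa I$ on $\{|t|\le\tau\}$ and that the maximizer $\bar t$ of $G_{\eps,w}$ satisfies $|\bar t|<\tau$. Let $(v_s)_s$ be a variation of $v\coloneqq f_{\bar t}^\#w$, and put
\[
w_s\coloneqq(f_{\bar t}^{-1})^\#v_s,\qquad p(s)\coloneqq P(T(w_s)).
\]
Then
\begin{equation}\label{eq:foc}
\frac{d}{ds}E_\eps(v_s)\Big|_{s=0}+2\Lambda\,p(0)\cdot p'(0)=0 .
\end{equation}
\end{lemma}

\begin{proof}
The function $G(s,t)\coloneqq E_\eps(f_t^\#w_s)$ is smooth. Indeed, for variations of the first kind it is a polynomial in $s$ whose coefficients are smooth in $t$. For variations of the second kind, both variables enter only through the metric. The function $p$ is smooth by \eqref{eq:charge} and \eqref{eq:push}, because the derivatives of $\beta$ are bounded. The same formulas show that $T(w_s)\weakto T(w)$ as $s\to0$, and the masses stay bounded. Hence $w_s$ is feasible for small $|s|$.

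For small $|s|$ we have $\nabla_t^2G(s,\cdot)\le-\kappa I$ on $\{|t|\le\tau\}$. Moreover, $\nabla_tG(0,\bar t)=0$. Therefore
\[
\max_{|t|\le\tau}G(s,t)\le G(s,\bar t)+\frac{|\nabla_tG(s,\bar t)|^2}{2\kappa}=E_\eps(v_s)+O(s^2).
\]
Let $\eta$ be the left hand side of \eqref{eq:foc}. Since $J_\eps(w)=E_\eps(v)+\Lambda|p(0)|^2$, we obtain
\[
0\le J_\eps(w_s)-J_\eps(w)\le s\eta+O(s^2)
\]
for both signs of $s$. Thus $\eta=0$.
\end{proof}

\section{Asymptotics of the Subproblem}\label{sec:asym}

We first verify the hypotheses of Lemma \ref{lem:cauchy} for small $\eps$. Then we show that the penalty term in \eqref{eq:foc} vanishes.

\subsection{Strict Convergence of the Minimizers}

\begin{lemma}\label{lem:strict}
Let $w_\eps$ minimize \eqref{eq:tr}. Then $w_\eps$ converges strictly to $\Sigma$.
\end{lemma}

\begin{proof}
Let $\tilde w_\eps$ be the family from Proposition \ref{prp:gamma}(b). Corollary \ref{cor:concave}(b) and $P(\cS)=0$ give $J_\eps(\tilde w_\eps)\to|\Sigma|$. Hence
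\[
\limsup_{\eps\to0}\big(E_\eps(w_\eps)+\Lambda|P(T(w_\eps))|^2\big)\le\limsup_{\eps\to0}J_\eps(w_\eps)\le|\Sigma| .
\]
By Proposition \ref{prp:gamma}(a), every sequence $\eps_j\to0$ has a subsequence along which the charges converge to an integral cycle $T$ with $\Mass(T)+\Lambda|P(T)|^2\le|\Sigma|$. The constraint gives $\|T-\cS\|_*\le\Delta$. Lemma \ref{lem:white} implies $T=\cS$. Proposition \ref{prp:gamma}(a) then also gives $\liminf_{\eps\to0} E_\eps(w_\eps)\ge|\Sigma|$.
\end{proof}

\subsection{Stationarity and the Main Result}

\begin{theorem}\label{thm:main}
Let $n\ge4$, let $\lambda_\eps$ satisfy \eqref{eq:coupling}, and let $\Sigma$ satisfy Assumption \ref{ass:sigma}. Then for all small $\eps>0$ there is a stationary pair $v_\eps=(A_\eps,\Phi_\eps)\in\X$ with $|\Phi_\eps|\le1$ such that the following statements hold.
\begin{enumerate}
\item As $\eps\to0$, we have $e_\eps(v_\eps)\vol\weakto\Ha^m\mres\Sigma$ and $-\frac1{2\pi}\langle F_{A_\eps}\wedge d_{A_\eps}\Phi_\eps\rangle\weakto\cS$.
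\item Up to gauge, $v_\eps$ is a smooth solution of \eqref{eq:p} on an $SU(2)$-bundle over $M\setminus S_\eps$, where $S_\eps$ is closed and $\Ha^{n-4}(S_\eps)=0$. In particular, $S_\eps=\emptyset$ if $n=4$.
\item If $\Sigma$ has Morse index $\ell\ge1$, there is an $\ell$-parameter local variation along which $E_\eps$ has a nondegenerate local maximum at $v_\eps$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $w_\eps$ minimize \eqref{eq:tr}. By Lemma \ref{lem:strict} and Corollary \ref{cor:concave}, the hypotheses of Lemma \ref{lem:cauchy} hold for small $\eps$, and the maximizers $t_\eps$ tend to zero. We set $v_\eps\coloneqq f_{t_\eps}^\#w_\eps$. By Corollary \ref{cor:concave}(b) and \eqref{eq:push}, $v_\eps$ converges strictly to $\Sigma$.

\textbf{The penalty vanishes.} We apply \eqref{eq:foc} to $N$ local variations $k^1_s,\dots,k^N_s$. For $a\le\ell$ we take
\[
k^a_s\coloneqq f_{t_\eps+s\mathbf e_a}\circ f_{t_\eps}^{-1},
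\]
where $\mathbf e_a$ is the $a$-th unit vector of $\R^\ell$. The energy along this variation is $G_{\eps,w_\eps}(t_\eps+s\mathbf e_a)$, which has derivative zero at $s=0$. For $a>\ell$ we take the flow of a Killing field whose normal part on $\Sigma$ is $\phi_a$. The energy is constant along this variation.

Let $X_a^\eps$ be the initial velocity of $k^a_s$. By \eqref{eq:push}, the $N$ identities \eqref{eq:foc} read
\[
\sum_{b\le N}Y^\eps_{ab}\,P_b(T(w_\eps))=0,\qquad
Y^\eps_{ab}\coloneqq T(v_\eps)\big(\mathcal L_{X^\eps_a}(f_{t_\eps}^{-1})^*\omega_b\big).
\]
As $\eps\to0$, the maps $f_{t_\eps}$ converge smoothly to the identity, and $X_a^\eps$ converges smoothly to a vector field with normal part $\phi_a$ on $\Sigma$. Moreover, $T(v_\eps)\weakto\cS$ with bounded mass. By \eqref{eq:lie}, $Y^\eps$ tends to the identity matrix. Consequently $P(T(w_\eps))=0$ for all small $\eps$.

\textbf{The pair $v_\eps$ is stationary.} We have shown $p(0)=0$ in \eqref{eq:foc}, and $p(0)$ does not depend on the variation. Thus the derivative of $E_\eps$ vanishes along every variation of $v_\eps$.

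\textbf{The three statements.} Theorem \ref{thm:reg} gives the second statement and $|\Phi_\eps|\le1$, so that $\Psi_\eps=\Phi_\eps$. The first statement then follows from strict convergence and Lemma \ref{lem:weak}(a). The third follows from Corollary \ref{cor:concave}(a) with the local variation $t\mapsto f_{t_\eps+t}\circ f_{t_\eps}^{-1}$.
\end{proof}

\section{Conclusion}\label{sec:concl}

Every minimal submanifold that satisfies Assumption \ref{ass:sigma} is a concentration set of $SU(2)$ Yang--Mills--Higgs fields. This extends the theorem of \cite{DPP} from codimensions one and two to codimension three and to a nonabelian gauge group. At fixed $\eps$, the only compactness property that the construction uses is weak lower semicontinuity on a weakly closed class.

Two questions are left open. We do not know whether $S_\eps$ is empty for $n\ge5$ and small $\eps$. We have also not treated the limit with a fixed coupling $\lambda>0$, for which the Bogomolny bound is no longer sharp.

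\appendix

\section{Auxiliary Results}\label{app:aux}

Radial gauges with a generic center, which we use in the first lemma, also appear in \cite{TT}.

\begin{lemma}\label{lem:poincare}
Let $B$ be a ball of radius $r$ in $\R^n$. Let $A\in L^2$ and $F_A\in L^2$ in a neighborhood of $\bar B$. Then there is $h\in W^{1,2}(B;S^3)$ with $\int_B|A^h|^2\le Cr^2\int_B|F_A|^2$.
\end{lemma}

\begin{proof}
For $z\in B$ and $\varphi\ge0$ let $R_z\varphi(x)\coloneqq\int_0^1\varphi((1-\theta)z+\theta x)\,d\theta$. We use Jensen's inequality, and we integrate first in $x$ if $\theta\ge\frac12$ and first in $z$ otherwise. This gives
\[
\frac1{|B|}\int_B\int_B(R_z\varphi)^p\,dx\,dz\le2^n\int_B\varphi^p\qquad\text{for }p=1,2 .
\]
Let $A_j$ be mollifications of $A$. Since $dA\in L^1$ and $A\in L^2$, we have $F_{A_j}\to F_A$ in $L^1(B)$. After passing to a subsequence, we can therefore choose $z$ such that $R_z|F_{A_j}|\to R_z|F_A|$ in $L^1(B)$ and $\int_B(R_z|F_A|)^2\le2^{n+1}\int_B|F_A|^2$.

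Let $h_j$ be the radial gauge of $A_j$ with center $z$. The usual formula for a connection in radial gauge gives $|dh_j+A_jh_j|\le2rR_z|F_{A_j}|$. Hence $(h_j)_j$ is bounded in $W^{1,1}$, and a subsequence converges almost everywhere to some $h$ with $|h|=1$. Passing to the limit in distributions yields $|dh+Ah|\le2rR_z|F_A|$. This proves both $h\in W^{1,2}$ and the estimate.
\end{proof}

For every small $r>0$ we fix geodesic balls $B_\alpha\subset M$ of radius $r$ with two properties. The concentric balls of radius $r/2$ cover $M$, and the $B_\alpha$ split into at most $C(n)$ families of pairwise disjoint balls. We also fix a partition of unity $\eta_\alpha\in C_c^\infty(B_\alpha)$ with $|d\eta_\alpha|\le C/r$. For $(A,\Phi)\in\X$, Lemma \ref{lem:poincare} in normal coordinates gives gauges $h_\alpha$ on $B_\alpha$ such that $b_\alpha\coloneqq A^{h_\alpha}$ satisfies
\begin{equation}\label{eq:local}
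\sum_\alpha\int_{B_\alpha}|b_\alpha|^2\le Cr^2\int_M|F_A|^2 .
\end{equation}
The next lemma is a covariant version of the projection argument of Hardt, Kinderlehrer, and Lin \cite{HKL}.

\begin{lemma}\label{lem:proj}
Let $k\in\{3,4\}$, and let $\nabla$ be a metric connection on $M\times\R^k$ with coefficients in $L^2$. Assume that on each $B_\alpha$ there is an orthonormal frame of class $W^{1,2}$ in which $\nabla$ has the connection form $\Gamma_\alpha$. Then for every $s\in W^{1,2}(M;\R^k)$ with $|s|\le1$ there is $u\in W^{1,2}(M;S^{k-1})$ such that $|u-s|\le C(1-|s|)$ and
\[
\int_M|\nabla u|^2\le C\int_M\Big(|\nabla s|^2+\frac{(1-|s|)^2}{r^2}\Big)+C\sum_\alpha\int_{B_\alpha}|\Gamma_\alpha|^2 .
\]
The constant $C$ depends only on $M$.
\end{lemma}

\begin{proof}
For $|a|<\frac12$ let $\pi_a$ project the closed unit ball of $\R^k$, without the point $a$, onto $S^{k-1}$ along rays from $a$. Then $|D\pi_a(z)|\le C/|z-a|$ and $|\pi_a(z)-z|\le3(1-|z|)$.

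Let $z$ represent $s$ in the frame on $B_\alpha$, so that $|dz|\le|\nabla s|+|\Gamma_\alpha|$. Since $k\ge3$, the function $|\cdot|^{-2}$ is locally integrable on $\R^k$. Averaging over $a$ therefore gives a point $a$ with $\pi_a(z)\in W^{1,2}(B_\alpha)$ and $\int_{B_\alpha}|d(\pi_a(z))|^2\le C\int_{B_\alpha}|dz|^2$. Let $\zeta\in C_c^\infty(B_\alpha;[0,1])$ equal $1$ on the concentric ball of radius $r/2$, with $|d\zeta|\le C/r$. We replace $z$ by $z+\zeta(\pi_a(z)-z)$.

The new section $s'$ satisfies $|s'|\le1$ and $|s'-s|\le3(1-|s|)$, and hence $1-|s'|\le4(1-|s|)$. It has unit length on the smaller ball and wherever $s$ has. Moreover,
\[
\int_{B_\alpha}|\nabla s'|^2\le C\int_{B_\alpha}\big(|\nabla s|^2+r^{-2}(1-|s|)^2+|\Gamma_\alpha|^2\big).
\]
We carry out this replacement simultaneously on all balls of one family, and then proceed to the next family. After at most $C(n)$ rounds we obtain $u$.
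\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weak}]
\textbf{Claim (a).} The formula for $T(w)$ is equivalent to the weak Bianchi identity
\[
I(\Psi)\coloneqq\int_M\big\langle F_A\wedge(d_A\Psi\wedge\omega+\Psi\,d\omega)\big\rangle=0
\]
for smooth $m$-forms $\omega$. Let $c_\alpha$ be the mean of $\Psi_\alpha\coloneqq h_\alpha^{-1}\Psi h_\alpha$ over $B_\alpha$, and let $\Psi^r\coloneqq\sum_\alpha\eta_\alpha h_\alpha c_\alpha h_\alpha^{-1}$. Poincar\'e's inequality gives
\[
\int_{B_\alpha}|\Psi_\alpha-c_\alpha|^2\le Cr^2\int_{B_\alpha}\big(|d_A\Psi|^2+|b_\alpha|^2\big).
\]
Hence $\Psi^r\to\Psi$ in $L^2$ as $r\to0$, and
\[
d_A\Psi^r=\sum_\alpha h_\alpha\big(d\eta_\alpha\,(c_\alpha-\Psi_\alpha)+\eta_\alpha[b_\alpha,c_\alpha]\big)h_\alpha^{-1}
\]
is bounded in $L^2$. Thus $d_A\Psi^r\weakto d_A\Psi$ in $L^2$, and $I(\Psi^r)\to I(\Psi)$. On the other hand,
\[
I(\Psi^r)=\sum_\alpha\int\big\langle(db_\alpha+b_\alpha\wedge b_\alpha)\wedge c_\alpha\,d(\eta_\alpha\omega)\big\rangle
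+\sum_\alpha\int\big\langle F_{b_\alpha}\wedge[b_\alpha,c_\alpha]\big\rangle\wedge\eta_\alpha\omega .
\]
In the first sum, the terms with $db_\alpha$ integrate to zero. By \eqref{eq:local},
\[
|I(\Psi^r)|\le C\sum_\alpha\int_{B_\alpha}\big(r^{-1}|b_\alpha|^2+|F_A||b_\alpha|\big)\le Cr\int_M|F_A|^2\to0 .
\]
This proves the formula. On every orthonormal triple of vectors, $\langle F_A\wedge d_A\Psi\rangle$ is bounded by $|F_A||d_A\Phi|\le2\pi e_\eps(w)$. The two estimates follow.

\textbf{Claim (b).} We show that, after changing gauges, a subsequence of $(A_j)_j$ converges strongly in $L^2$. Let $h_{\alpha,j}$ and $b_{\alpha,j}$ be as in \eqref{eq:local} for $A_j$.

First we fix one radius $r$ and apply Lemma \ref{lem:proj} with $\R^4=\HH$, $\nabla h=dh+A_jh$, and $s=0$. The frames are left multiplication by $h_{\alpha,j}$. For $|h|=1$ we have $|\nabla h|=|A_j^h|$. Thus we may assume that $(A_j)_j$ is bounded in $L^2$ and that $A_j\weakto A$.

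Now let $r$ be arbitrary. The $h_{\alpha,j}$ are bounded in $W^{1,2}(B_\alpha)$. Along a subsequence they converge weakly, and strongly in $L^2$, to gauges $h_\alpha$. Then $b_{\alpha,j}\weakto b_\alpha\coloneqq A^{h_\alpha}$, so $\sum_\alpha\int|b_\alpha|^2\le Cr^2$. We consider the metric connection
\[
\nabla h\coloneqq dh+A_jh-hA ,
\]
for which $|\nabla h|=|A_j^h-A|$ if $|h|=1$. In the frame $h=h_{\alpha,j}\,z\,h_\alpha^{-1}$ it reads $dz+b_{\alpha,j}z-zb_\alpha$. The sections $s_j\coloneqq\sum_\alpha\eta_\alpha h_{\alpha,j}h_\alpha^{-1}$ tend to $1$ in $L^2$, and
\[
\nabla s_j=\sum_\alpha d\eta_\alpha\,(h_{\alpha,j}h_\alpha^{-1}-1)+\sum_\alpha\eta_\alpha h_{\alpha,j}(b_{\alpha,j}-b_\alpha)h_\alpha^{-1}.
\]
Lemma \ref{lem:proj} gives gauges $u_j$ with $\limsup_j\int|A_j^{u_j}-A|^2\le Cr^2$. The form $A$ does not depend on $r$. By a diagonal argument we may therefore assume $A_j\to A$ in $L^2$.

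The fields $\Phi_j$ are now bounded in $L^4\cap W^{1,4/3}$. A subsequence converges to some $\Phi$ in $L^2$ and almost everywhere. The products $A_j\wedge A_j$ and $[A_j,\Phi_j]$ converge in $L^1$. Hence $F_{A_j}\weakto F_A$ and $d_{A_j}\Phi_j\weakto d_A\Phi$ in $L^2$, and $w\coloneqq(A,\Phi)\in\X$. Lower semicontinuity follows from convexity and Fatou's lemma. The charges converge by \eqref{eq:charge}.
\end{proof}

\section{The Large Mass Limit of Weak Pairs}\label{app:gamma}

\begin{proof}[Proof of Proposition \ref{prp:gamma}(a)]
By Lemma \ref{lem:weak}(a), the limits $T$ and $\mu$ exist along a subsequence, and $T$ is an exact current of finite mass. We drop the index $j$ where possible.

\textbf{Reduction to maps into $S^2$.} Let $\delta\coloneqq\eps/\sqrt{\lambda_\eps}$, which tends to zero by \eqref{eq:coupling}. The energy bound gives
\[
\int|F_A|^2\le C/\eps,\qquad\int|d_A\Phi|^2\le C\eps,\qquad\int(1-|\Phi|)^2\le C\eps\delta^2 .
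\]
We apply Lemma \ref{lem:proj} with $\nabla=d_A$, $s=\Phi/\max\{1,|\Phi|\}$, and $r^2=\eps\delta$. By \eqref{eq:local} we obtain $u\in W^{1,2}(M;S^2)$ with
\[
\int|d_Au|^2\le C(\eps+\delta)\qquad\text{and}\qquad\int|F_A||u-\Psi|\le C\delta .
\]
Expanding $D_iu=\partial_iu+2A_i\times u$ gives 't~Hooft's identity
\[
2\langle F_A,u\rangle+u^*\!\vol_{S^2}=2\,d\langle A,u\rangle+\Theta,\qquad\Theta_{ik}\coloneqq\langle u,D_iu\times D_ku\rangle .
\]
Thus $T(w_j)-\frac1{4\pi}d(u_j^*\vol_{S^2})$ is the differential of a $2$-form that tends to zero in $L^1$. The same holds for $T-T(w_j)=dd^*\mathsf G(T-T(w_j))$, where $\mathsf G$ is the Green operator of the Hodge Laplacian, because $d^*\mathsf G$ is compact from measures to $L^1$. Hence
\begin{equation}\label{eq:primitive}
T=d\Big(\frac1{4\pi}u_j^*\vol_{S^2}+\gamma_j\Big)\quad\text{for all }j,\qquad\gamma_j\to0\text{ in }L^1 .
\end{equation}

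\textbf{Integrality.} We use the rectifiable slices theorem \cite{W99,JSo}. It states that a normal $m$-current in $\R^n$ is integer rectifiable if almost all of its slices by coordinate planes of dimension $n-m$ are finite integer combinations of Dirac masses.

In a chart, we split the coordinates as $(x,z)\in\R^3\times\R^m$ in any of the possible ways. For almost all $z$ the slice $T_z$ is a finite measure. Up to sign, it is the differential of the restriction of the $2$-form in \eqref{eq:primitive} to the plane. For almost all $(z,x,\rho)$, the number $\pm T_z(B_\rho(x))$ is therefore the integral of this form over $\partial B_\rho(x)\times\{z\}$. The first summand contributes the degree of a $W^{1,2}$-map between $2$-spheres, which is an integer. The contribution of $\gamma_j$ tends to zero almost everywhere along a subsequence. Thus $T_z(B_\rho(x))\in\Z$.

Shrinking the balls shows that the atoms of $T_z$ have integer weights, so there are finitely many. The nonatomic part takes values in $\Z\cap(-1,1)$ on almost all small balls, so it vanishes. Hence $T$ is integral.

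\textbf{Lower bound.} Let $\vec T$ be the orientation of $T$. Lemma \ref{lem:weak}(a) gives $|\langle\omega,\vec T\rangle|\,\|T\|\le\mu$ on the domain of any smooth simple unit $m$-form $\omega$. Since $\vec T$ is simple, the supremum over a suitable countable family of such forms gives $\|T\|\le\mu$.
\end{proof}

For part (b) we insert a singular map into $S^2$, of the type constructed in \cite{ABO}, into the ansatz of 't~Hooft and Polyakov.

\begin{proof}[Proof of Proposition \ref{prp:gamma}(b)]
Let $\delta>0$.

\textbf{The profile.} For a locally Lipschitz map $u$ into $S^2$ and Lipschitz functions $H$ and $K$, let $\Phi=Hu$ and $A=-\frac12(1-K)\,u\times du$. A computation gives
\begin{equation}\label{eq:ansatz}
d_A\Phi=u\,dH+HK\,du,\qquad
F_A=\tfrac12dK\wedge(u\times du)-\tfrac12(1-K^2)\,u\,u^*\!\vol_{S^2}.
\end{equation}
On $\R^3$, the choice $u=y/|y|$, $H=\coth2|y|-1/(2|y|)$, and $K=2|y|/\sinh2|y|$ is the Prasad--Sommerfield monopole \cite{JT}. It satisfies
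\[
\frac1{4\pi}\int_{\R^3}|F_A|^2+|d_A\Phi|^2=\int_0^\infty\big(H(1-K^2)\big)'=1 .
\]
By cutting off, we obtain Lipschitz profiles $H,K:[0,\infty)\to[0,1]$ with $(H,K)=(0,1)$ near $0$ and $(H,K)=(1,0)$ near $\infty$, for which the left hand side is at most $1+\delta$.

\textbf{A singular map.} We take a smooth triangulation of $M$ in which $\Sigma$ is a subcomplex. Let $\Sigma'$ be its $(n-4)$-skeleton and $\varrho\coloneqq\dist(\cdot,\Sigma\cup\Sigma')$. By Assumption \ref{ass:sigma}, $\cS=\partial R$ for a simplicial integer chain $R$.

We first define $u$ on the $3$-skeleton of the dual cell decomposition. It is constant on the $1$-skeleton. On the $2$-cell dual to an $(n-2)$-simplex, it is a Lipschitz map whose degree is the coefficient of that simplex in $R$. With suitable orientations, the degree on the boundary of the $3$-cell dual to an $m$-simplex is then $1$ if the simplex lies in $\Sigma$, and $0$ otherwise. In the first case we extend $u$ zero-homogeneously from the center $c$ of the cell. In the second case we take a Lipschitz extension.

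Every $n$-simplex of the barycentric subdivision is the join of a face in $\Sigma'$ and a face in the dual $3$-skeleton. For points $a$ and $b$ of these faces and $0<s\le1$ we put $u((1-s)a+sb)\coloneqq u(b)$. In the first case $|du|\le C/(s|b-c|)$ and $\varrho\le Cs|b-c|$. In the second case $|du|\le C/s$ and $\varrho\le Cs$. Thus $u$ is locally Lipschitz outside $\Sigma\cup\Sigma'$, satisfies $\varrho|du|\le C$, and has degree one around $\Sigma$.

\textbf{Normalization near $\Sigma$.} Let $D$ be a union of closed discs, one in the interior of each $m$-simplex of $\Sigma$. Near $D$ we choose an oriented orthonormal normal frame, which gives Fermi coordinates $(x,y)\in\Sigma\times\R^3$. For small $\rho_0$, let $\rho:\Sigma\to[0,\rho_0]$ be $1$-Lipschitz, supported near $D$, and equal to $\rho_0$ on $D$. Where $|y|<\rho(x)$, we replace $u(x,y)$ by $u(x,\rho(x)y/|y|)$. We still have $\varrho|du|\le C_1$, with $C_1$ independent of $D$.

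Over $D$ we now have $u=U_0(x,y/|y|)$ for $|y|\le\rho_0$. The components of $D$ are contractible and the degree is one. Hence there is a Lipschitz homotopy $U_\theta:D\times S^2\to S^2$ from $U_0$ to the projection $U_1$ onto $S^2$. We replace $u$ by $U_{\zeta(x)\xi(|y|)}(x,y/|y|)$. Here $\zeta$ and $\xi$ are cutoff functions supported in the interior of $D$ and in $[0,\rho_0)$, and $\xi=1$ near $0$. Then $u=y/|y|$ near the interior $D'$ of $\{\zeta=1\}$.

For $x\in\Sigma$ let $L(x)$ be the essential upper limit of $\varrho|du|$ at $x$. Outside $D$ we have $L\le C_1$. On $D$, the function $L$ is bounded in terms of the homotopy, independently of $\zeta$. By choosing first $D$ and then $\zeta$, we can therefore make $\int_{\Sigma\setminus D'}(1+L^4)\,d\Ha^m$ arbitrarily small.

\textbf{The energy.} Let $w_\eps\in\X$ be given by the ansatz with $u$, $H(\varrho/\eps)$, and $K(\varrho/\eps)$. By \eqref{eq:ansatz},
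\[
e_\eps(w_\eps)\le C_{H,K}\,(1+\varrho^4|du|^4)\,\frac{\eps}{(\eps+\varrho)^4}.
\]
The integral of $\eps(\eps+\dist(\cdot,\Sigma'))^{-4}$ is $O(\eps|\log\eps|)$. The measures $\eps(\eps+\dist(\cdot,\Sigma))^{-4}\vol$ converge to a multiple of $\Ha^m\mres\Sigma$. Hence every limit $\mu$ of the energy measures satisfies $\mu\le C_{H,K}(1+L^4)\Ha^m\mres\Sigma$.

Near $D'$ the pair is the rescaled profile in the variable $y$. The metric there is a product up to $O(|y|)$, and the potential contributes $O(\lambda_\eps)$. Thus $\mu(D')\le(1+\delta)|\Sigma|$. For suitable $D$ and $\zeta$ we obtain $\limsup_{\eps\to0} E_\eps(w_\eps)\le(1+\delta)|\Sigma|+\delta$.

Near $D'$ the charge is $\frac1{4\pi}d(H(1-K^2))\wedge u^*\!\vol_{S^2}$, which has integral one over each normal fiber. By part (a), every limit of the charges is an integral cycle supported in $\Sigma$. It equals $\cS$ near $D'$, and we may assume that $D'$ meets every component of $\Sigma$. The constancy theorem gives $T(w_\eps)\weakto\cS$. A diagonal argument for $\delta\to0$ and the lower bound from part (a) complete the proof.
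\end{proof}

\section{Partial Regularity of Stationary Pairs}\label{app:reg}

For a ball $B\subset\R^n$ we use the Morrey norms
\[
[\varphi]_{p,B}\coloneqq\sup_{x,\rho}\Big(\rho^{4-n}\int_{B\cap B_\rho(x)}|\varphi|^p\Big)^{1/p}.
\]
We need the gauge theorem of Meyer and Rivi\`ere \cite{MR} and of Tao and Tian \cite{TT}, which is Uhlenbeck's theorem for $n=4$. If $A$ is smooth on the closed unit ball and $[F_A]_{2,B_1}$ is smaller than a dimensional constant, then there is a gauge $h$ on $B_1$ such that
\begin{equation}\label{eq:coulomb}
\dvg A^h=0\qquad\text{and}\qquad[A^h]_{4,B_1}+[\nabla A^h]_{2,B_1}\le C[F_A]_{2,B_1}.
\end{equation}
We extend this theorem to our class. The approximation uses almost idempotent matrices, as in the theory of almost flat bundles \cite{CGM}.

\begin{lemma}\label{lem:coulomb}
Let $A\in L^2(B_2)$ and $F_A\in L^2(B_2)$, and let $\eta\coloneqq[F_A]_{2,B_2}$ be smaller than a dimensional constant. Then there is $h\in W^{1,2}(B_1;S^3)$ such that \eqref{eq:coulomb} holds with the right hand side $C\eta$.
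\end{lemma}

\begin{proof}
For small $r$ we cover $\bar B_1$ by balls $B_r(x_\alpha)$ such that the balls $B_{10r}(x_\alpha)$ lie in $B_2$ and have bounded overlap. We choose $\chi_\alpha\in C_c^\infty(B_r(x_\alpha))$ with $\sum\chi_\alpha^2=1$ near $\bar B_1$ and $|d\chi_\alpha|\le C/r$. Let $h_\alpha$ be the gauge from Lemma \ref{lem:poincare} on $B_{5r}(x_\alpha)$, and let $b_\alpha\coloneqq A^{h_\alpha}$. Let $\varphi_\gamma$ be the quadratic mean of $|F_A|$ over $B_{10r}(x_\gamma)$, so that $r^2\varphi_\gamma\le C\eta$. When we work on $B_r(x_\gamma)$, the symbol $\mathcal O$ denotes any term whose squared integral is at most $Cr^n(r^2\varphi_\gamma)^2$.

\textbf{A smooth connection.} We call two indices adjacent if their balls of radius $r$ meet. Let $\alpha,\alpha',\gamma$ be pairwise adjacent. We have $|d(\bar h_\alpha h_{\alpha'})|\le|b_\alpha|+|b_{\alpha'}|$. Poincar\'e's inequality on $B_{5r}(x_\alpha)\cap B_{5r}(x_{\alpha'})$ shows that the mean of $\bar h_\alpha h_{\alpha'}$ over this set is close to $S^3$. Its normalization $c_{\alpha\alpha'}\in S^3$ satisfies $\bar h_\alpha h_{\alpha'}=c_{\alpha\alpha'}+\mathcal O$ on $B_r(x_\gamma)$. Consequently
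\[
c_{\alpha'\alpha}=\bar c_{\alpha\alpha'},\qquad|c_{\alpha\alpha'}-c_{\alpha\gamma}\bar c_{\alpha'\gamma}|\le Cr^2\varphi_\gamma .
\]
We consider the smooth Hermitian quaternionic matrix $p\coloneqq(\chi_\alpha\chi_{\alpha'}c_{\alpha\alpha'})_{\alpha,\alpha'}$. On $B_r(x_\gamma)\cap\bar B_1$ only a bounded number of its entries are nonzero, and we compare it with $zz^*$ for the unit column vector $z\coloneqq(\chi_\alpha c_{\alpha\gamma})_\alpha$. This vector satisfies
\begin{equation}\label{eq:flat}
z^*dz=0\qquad\text{and}\qquad dz^*\wedge dz=0 .
\end{equation}
We have $|p-zz^*|+r|d(p-zz^*)|\le Cr^2\varphi_\gamma$. For small $\eta$, the spectral projection $q$ of $p$ that belongs to the spectrum near $1$ is therefore smooth, has rank one, and satisfies
\begin{equation}\label{eq:q}
|q-zz^*|+r|d(q-zz^*)|\le Cr^2\varphi_\gamma .
\end{equation}
The image of $q$ is a quaternionic line bundle over $\bar B_1$, so it has a smooth unit section $s$. The connection $A_r\coloneqq s^*ds$ has the curvature $s^*dq\wedge dq\,s$. By \eqref{eq:flat}, the expression $q\,dq\wedge dq\,q$ vanishes if $q$ is replaced by $zz^*$. Since $|dz|\le C/r$, estimate \eqref{eq:q} gives $|F_{A_r}|\le C\varphi_\gamma$ on $B_r(x_\gamma)\cap B_1$. Treating radii below and above $r$ separately, we obtain $[F_{A_r}]_{2,B_1}\le C\eta$.

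Multiplying $s$ on the right by a gauge changes $A_r$ by that gauge. By \eqref{eq:coulomb} we may therefore assume $\dvg A_r=0$ and $[A_r]_{4,B_1}+[\nabla A_r]_{2,B_1}\le C\eta$.

\textbf{Comparison with $A$.} Let $Z\coloneqq(\chi_\alpha\bar h_\alpha)_\alpha$, $Z'\coloneqq(d\chi_\alpha\,\bar h_\alpha)_\alpha$, and $u_r\coloneqq Z^*s$. Then $|u_r|\le1$. On $B_r(x_\gamma)\cap B_1$ we have
\[
Z=z\bar h_\gamma+\mathcal O,\qquad Z'=dz\,\bar h_\gamma+\mathcal O/r,\qquad s=zz^*s+\mathcal O .
\]
In particular $|u_r|=1+\mathcal O$. Using $dh_\alpha=h_\alpha b_\alpha-Ah_\alpha$ and $ds=sA_r+dq\,s$, we compute
\begin{align*}
du_r+Au_r-u_rA_r&=Z'^*s+Z^*dq\,s+\sum_\alpha\chi_\alpha h_\alpha b_\alpha s_\alpha\\
&=h_\gamma\big(dz^*z+z^*d(zz^*)z\big)z^*s+\mathcal O/r=\mathcal O/r ,
\end{align*}
where the last step is \eqref{eq:flat}. Summation over $\gamma$ shows that the left hand side has norm at most $Cr\|F_A\|_{L^2}$ in $L^2(B_1)$.

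Thus $u_r$ and $A_r$ are bounded in $W^{1,2}(B_1)$. Their weak limits $h$ and $A'$ along a sequence $r\to0$ satisfy $|h|=1$ and $dh+Ah=hA'$. Hence $A^h=A'$, and $A'$ inherits the asserted properties from $A_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Constants may depend on $\eps$ and $\lambda_\eps$ in this proof.

\textbf{The Higgs field.} By bounded approximation, the weak form of \eqref{eq:p} holds for all test fields in $W^{1,2}\cap L^\infty$. It is therefore preserved by changes of gauge. We test the second equation with $\psi=\min\{(|\Phi|-1)_+,1\}\Phi/|\Phi|$. Because $\langle d_A\Phi,d_A\psi\rangle\ge0$, this gives $|\Phi|\le1$. Testing with $\zeta^2\Phi$ for a cutoff function $\zeta$ then gives
\begin{equation}\label{eq:cacc}
\int_{B_\rho(x)}|d_A\Phi|^2\le C\rho^{n-2}.
\end{equation}

\textbf{Monotonicity.} We follow Price \cite{Pr}. Stationarity along the flow of a vector field $X$ implies
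\[
\Big|\int|F_A|^2\dvg X-2\sum_i\langle\iota_{\nabla_{e_i}X}F_A,\iota_{e_i}F_A\rangle\Big|\le C\int|\nabla X|\,(1+|d_A\Phi|^2).
\]
Let $r$ be the distance to $x$, and let $\xi$ be smooth and nonincreasing with $\xi=1$ on $[0,\frac12]$ and $\xi=0$ on $[1,\infty)$. We insert $X=\xi(r/\rho)\,r\nabla r$ for small $\rho$. The term with $|\iota_{\nabla r}F_A|^2$ has a favorable sign. By \eqref{eq:cacc}, the function $I(\rho)\coloneqq\rho^{4-n}\int\xi(r/\rho)|F_A|^2$ therefore satisfies $I'\ge-C\rho I-C\rho$. Hence
\begin{equation}\label{eq:mono}
\rho^{4-n}\int_{B_\rho(x)}|F_A|^2\le C\Big(R^{4-n}\int_{B_R(x)}|F_A|^2+R^2\Big)\qquad\text{for small $R$ and }\rho\le R .
\end{equation}

Since $|F_A|^2\in L^1$, we have $R^{4-n}\int_{B_R(x_0)}|F_A|^2\to0$ for $\Ha^{n-4}$-almost every $x_0$, and for every $x_0$ if $n=4$. It suffices to find a smooth gauge near each such point, because the set $S$ of points without a smooth gauge nearby is closed.

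\textbf{Decay.} We argue as in \cite{MR}, in normal coordinates at $x_0$. For a ball $B$ let $\mathcal N(B)\coloneqq[A]_{4,B}+[\nabla A]_{2,B}$. Let $\eta\in(0,1)$. By \eqref{eq:mono}, Lemma \ref{lem:coulomb}, and scaling, there are $R>0$ and a gauge on $B_R$ in which $\dvg A=0$ and $\mathcal N(B_R)\le\eta$. The first equation in \eqref{eq:p} takes the form
\[
\mathsf LA=W,\qquad|W|\le C\big(|A||\nabla A|+|A|^3+|A|^2+|d_A\Phi|\big).
\]
Here $\mathsf L$ is a linear second-order system with smooth coefficients that depend only on the metric, and its principal part at the origin is the Laplacian. For $B=B_\rho(x)\subset B_R$, H\"older's inequality and \eqref{eq:cacc} give
\[
[W]_{4/3,B}\le C(\mathcal N(B)^2+\rho^2).
\]

Let $A_1$ be the potential of $\mathbf 1_BW$ for the Green matrix of $\mathsf L$ on a fixed small ball. Then $|A_1|$ and $|\nabla A_1|$ are bounded by multiples of the Riesz potentials of $\mathbf 1_B|W|$ of orders two and one. Adams' theorem \cite{Ad} gives $[A_1]_{4,B}+[\nabla A_1]_{2,B}\le C[W]_{4/3,B}$. The remainder $A_2\coloneqq A-A_1$ solves $\mathsf LA_2=0$ in $B$. Interior estimates give $\rho|A_2|+\rho^2|\nabla A_2|\le C[A_2]_{4,B}$ on $B_{\rho/2}(x)$. For $\theta\le\frac12$ we obtain
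\[
\mathcal N(B_{\theta\rho}(x))\le C(\theta+\eta)\,\mathcal N(B_\rho(x))+C\rho^2,
\]
with $C$ independent of $\theta$, $\eta$, and $R$.

We choose $\theta$ with $2C\theta\le\theta^{3/4}$ and take $\eta\coloneqq\theta$. Iteration gives $\mathcal N(B_\rho(x))\le C_R\,\rho^{3/4}$ for $x\in B_{R/2}$ and $\rho\le R/2$. Hence $\int_{B_\rho(x)}|W|\le C_R\,\rho^{n-3/2}$. The Riesz potential of order two of such a function is bounded, so $A$ is bounded near $x_0$.

Now $(A,\Phi)\in W^{1,2}\cap L^\infty$ solves a linear elliptic system with smooth coefficients and a right hand side bounded by $C(1+|\nabla A|+|\nabla\Phi|)$. Repeated $W^{2,p}$-estimates and then Schauder estimates show that $(A,\Phi)$ is smooth near $x_0$.
\end{proof}

\end{document}
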